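\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gdeg}{gdeg}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\bK}{\bar K}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}
\title{Points of bounded degree in the fibers of a cover of curves and
a uniform complement to Hilbert's irreducibility theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1892 Hilbert proved that an irreducible polynomial
$F\in\QQ[T,Z]$ has many irreducible specializations $F(a,Z)$. There may
be infinitely many reducible ones as well, and we ask how far these can
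split. We show that for each $d$ there is a number $N(d)$ such that, for
every cover of curves over a number field, all but finitely many fibers
contain at most $N(d)$ algebraic points of degree at most $d$. This
extends Merel's theorem from isogenies to arbitrary covers.

For rational fibers of covers over $\QQ$ the bound is polynomial in $d$.
Consequently, if $F$ is absolutely irreducible of degree $n$ in $Z$, then
for all but finitely many $a\in\QQ$ the polynomial $F(a,Z)$ has an
irreducible factor of degree at least $cn^{1/10}$, with $c>0$ absolute.
For $F=f(Z)-T$ the number of roots of degree at most $d$ is $O(d^2)$,
which is best possible.

The problem translates into one about the short orbits of a subgroup of
the monodromy group. We show that many short orbits force the cover,
after removal of a piece of small degree, to contain a piece whose Galois
closure has genus at most $1$. The remaining arithmetic concerns roots of
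unity and torsion points of elliptic curves.
\end{abstract}

\section{Introduction}

In 1892 Hilbert \cite{Hil} showed that if $F\in\QQ[T,Z]$ is irreducible
and involves $Z$, then $F(a,Z)$ is irreducible for infinitely many
$a\in\QQ$. The other values of $a$ may also form an infinite set, and the
corresponding polynomials can have many small factors. For instance, if
$n=d!$ and $a$ is a nonzero $n$th power, then $Z^n-a$ has at least
$\varphi(1)+\dots+\varphi(d)\ge d^2/4$ roots of degree at most $d$. We
ask whether some other $F$ can do much worse for infinitely many $a$. The
question is best phrased geometrically.

\begin{Definition}
A \emph{curve} over a field $K$ is smooth, projective and geometrically
integral. A \emph{cover} is a non-constant $K$-morphism $f:X\to Y$ of
curves. If $K$ is a number field, then the \emph{degree} of $x\in X(\bK)$
is $[K(x):\QQ]$. The \emph{$d$-multiplicity} $m_d(f)$ is the largest
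integer $m$ such that $f^{-1}(a)$ contains at least $m$ points of degree
at most $d$ for infinitely many $a\in Y(\bK)$.
\end{Definition}

The problem is to bound $m_d(f)$ in terms of $d$ alone. If $f$ is an
isogeny of elliptic curves with kernel $E(K)_{\rm tors}$, then
$m_{2[K:\QQ]}(f)=\abs{E(K)_{\rm tors}}$. So a positive answer must contain
the first part of the following theorem. We will use both parts.

\begin{Theorem}[Merel \cite{Mer}; Clark and Pollack \cite{CP}]\label{tors}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$.
\begin{itemize}
\item[(a)] $\abs{E(K)_{\rm tors}}$ is bounded in terms of $d$.
\item[(b)] If $j(E)\in\QQ$, then
$\abs{E(K)_{\rm tors}}\le C_\epsilon d^{5/2+\epsilon}$ for each
$\epsilon>0$, where $C_\epsilon$ depends only on $\epsilon$.
\end{itemize}
\end{Theorem}

For other covers, the question has been studied for rational points.
Carney, Hortsch and Zieve showed that $m_1(f)\le6$ for polynomials $f$
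over $\QQ$ (see \cite{Zie}). For rational functions there are conjectures
with the constants $16$ \cite[Section~1]{NZ} and $32$ \cite{Nef}; the
second reference announces a proof in sufficiently large degree. These
numerical conjectures are not addressed here. In another direction, there
are precise results on reducible specializations under hypotheses on the
cover or its monodromy group, see \cite{Mul}, \cite{MN} and \cite{KoN}.
Kadets and Neftin \cite{KaN} study Hilbert's theorem for algebraic points
by means of genus and gonality estimates.

Our subject is arbitrary $d$, with no hypothesis on the cover. We know of
no earlier bound of this kind for $d\ge2$, even for rational functions.
It would not follow from a bound for rational points over each number
field of bounded degree. The points in question lie in fields which
change with the fiber, and $m$ of them may generate a field of degree
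$d^m$.

\begin{Theorem}\label{main}
There are numbers $N(d)$, and an absolute constant $c$, such that the
following holds.
\begin{itemize}
\item[(a)] $m_d(f)\le N(d)$ for every cover $f$ over a number field.
\item[(b)] Let $f:X\to Y$ be a cover over $\QQ$. For all but finitely many
$a\in Y(\QQ)$, and for every $d\ge1$, the fiber $f^{-1}(a)$ contains at
most $cd^{10}$ points of degree at most $d$.
\item[(c)] If $f\in\QQ[Z]$ is a non-constant polynomial, then (b) holds
with $cd^2$ in place of $cd^{10}$.
\end{itemize}
\end{Theorem}

By the example above, the exponent in (c) cannot be lowered. The finite
sets of exceptions come from theorems of Faltings, and we do not determine
them.

We take our strategy from the work of Guralnick, M\"uller and Saxl
\cite{GMS} on Schur's problem for rational functions, which in turn builds
on work of Fried. One rewrites the arithmetic property as a statement on
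orbits of the arithmetic and geometric monodromy groups. The
Riemann--Hurwitz formula then gives an alternative: either some inertia
element has many fixed points, or the Galois closure has genus at most
$1$. Group theory handles the first case, and the arithmetic of elliptic
curves and of Dickson polynomials handles the second. We call a cover
\emph{Euclidean} if its Galois closure over $\bK$ has genus at most $1$.
(This includes the sub-Euclidean types of \cite{GMS}.)

In \cite{GMS} one can pass to indecomposable covers and use the
classification of the finite simple groups. That is of no help here,
because bounds for the factors of a composition would get multiplied. We
work with imprimitive groups directly, using two isoperimetric
inequalities, and the classification is not needed.

The outcome is a statement about function fields. Let $K$ have
characteristic $0$, let $u$ be a transcendental, and let $\Lambda$ be an
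algebraic closure of $\bK(u)$. A point $x\in X(\Lambda)\setminus X(\bK)$
is called \emph{non-constant}. It is the same thing as a $K$-embedding
$K(X)\to\Lambda$, whose image we denote by $K(x)$. Set
\[
\deg_u x=[K(u,x):K(u)],\qquad \gdeg_u x=[\bK(u,x):\bK(u)]\le\deg_u x.
\]
We say that $x$ is \emph{regular} if it is non-constant and $K$ is
algebraically closed in $K(u,x)$.

\begin{Theorem}\label{structure}
Let $f:X\to Y$ be a cover over $K$, let $g$ be the genus of $X$, let
$t\in Y(\Lambda)$ be regular, and let $d\ge1$ be real. Set
$B=\{x\in f^{-1}(t):\gdeg_u x\le d\}$ and $c_0=6\cdot10^4$. Then $f$
factors over $K$ as
\[
X\stackrel{\pi}{\longrightarrow}X_0\stackrel{h}{\longrightarrow}Y_0
\longrightarrow Y
\]
with $h$ Euclidean, and there are $B_0\subseteq B$ and a point
$t_0\in Y_0(K(u,t))$ above $t$, such that
\begin{itemize}
\item[(i)] $\abs{B\setminus B_0}\le c_0d(d+g)$;
\item[(ii)] each $x\in B_0$ satisfies $h(\pi(x))=t_0$ and
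$[\bK(u,x):\bK(u,\pi(x))]=\deg\pi$.
\end{itemize}
\end{Theorem}

To see why $\pi$ appears, take $f=(Z^2+1)^m$ and $t=u^m$. All $2m$ points
$\pm\sqrt{\zeta u-1}$, $\zeta^m=1$, of the fiber have $\gdeg_u=2$. Yet $f$
has ramification type $(2,m,2m)$, so it is not Euclidean for $m\ge4$.

Section \ref{prep} translates the arithmetic problem, and Section
\ref{groups} contains the group theory. In Section \ref{genus} we prove
Theorem \ref{structure} and remove the dependence on $g$. Sections
\ref{euclid} and \ref{dickson} treat the Euclidean covers.

Since $d$ may be as large as we like in Theorem \ref{main}(b), we obtain a
weak form of irreducibility which has only finitely many exceptions.

\begin{Corollary}\label{hilbert}
There are absolute constants $c_1,c_2>0$ with the following property. Let
$F\in\QQ[T,Z]$ be absolutely irreducible of degree $n\ge1$ in $Z$. For all
but finitely many $a\in\QQ$, the polynomial $F(a,Z)$ has an irreducible
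factor of degree at least $c_1n^{1/10}$, and it has at most $c_2n^{9/10}$
irreducible factors.
\end{Corollary}

Zieve has suggested in lectures that bounds like the one for $m_1(f)$
might hold for generically finite morphisms in any fixed dimension, away
from a proper closed subset. Theorem \ref{main}(a) confirms this for
symmetric powers of covers. These include endomorphisms of $\mathbb P^r$
for every $r$.

\begin{Corollary}\label{sym}
Let $f:X\to Y$ be a cover over a number field $K$. Outside a proper closed
subset of $\operatorname{Sym}^rY$, the fibers of
$(\operatorname{Sym}^rX)(K)\to(\operatorname{Sym}^rY)(K)$ have at most
$N(r[K:\QQ])^r$ elements.
\end{Corollary}

\section{Arithmetic and geometric preparation}\label{prep}

\subsection{Four monodromy groups}\label{four}

Let $f:X\to Y$ be a cover of degree $n$ over a field $K$ of characteristic
$0$, and let $t\in Y(\Lambda)$ be non-constant. Set $\Omega=f^{-1}(t)$,
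and for real $d>0$ set
\[
\nu_K(f,t,d)=\abs{\{x\in\Omega:\deg_u x\le d\}}.
\]
This number does not decrease if $K$ is replaced by a finite extension.

Let $L\subset\Lambda$ be the compositum of the fields $\bK(x)$,
$x\in\Omega$. We have the arithmetic and geometric monodromy groups
\[
A=\Gal(L|K(t)),\qquad G=\Gal(L|\bK(t)).
\]
Let $D\le A$ and $H\le G$ be the images of $\Gal(\Lambda|K(u,t))$ and
$\Gal(\Lambda|\bK(u,t))$. All four groups act on $\Omega$ from the left,
and $G$ is finite, faithful and transitive. Moreover $G\trianglelefteq A$
and $H\trianglelefteq D$. For $x\in\Omega$ we have
\begin{equation}\label{orbit}
\deg_u x=\abs{Dx}\cdot\deg_u t,\qquad \gdeg_u x=\abs{Hx}\cdot\gdeg_u t.
\end{equation}
If $t$ is regular, then $D$ maps onto $A/G=\Gal(\bK|K)$, so $A=DG$. By
Galois theory, an $A$-invariant partition of $\Omega$ is the partition
into the fibers of a cover $X\to X'$ over $K$ through which $f$ factors.
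We write $G_x$ for a point stabilizer, and $\tau^c=c^{-1}\tau c$.

\subsection{Inertia groups and genera}

For a place $\mathfrak P$ of $L|\bK$ let $I_{\mathfrak P}\le G$ be its
inertia group, which is cyclic. For a subset $S\subseteq G$ define
\[
\rho(S)=\sum_{\mathfrak P}\abs{(I_{\mathfrak P}\setminus\{1\})\cap S}.
\]
This is additive on disjoint sets. If $S$ is a subgroup, and $g_S$ is the
genus of its fixed field, then the Riemann--Hurwitz formula reads
\begin{equation}\label{RH}
\rho(S)=2g_{\{1\}}-2-\abs{S}(2g_S-2).
\end{equation}

\begin{Lemma}\label{weight}
Let $\sigma$ generate an inertia group, let $e\ge1$, and set
$\tau=\sigma^e$. If $S$ and $S'$ are subgroups of $G$, then
\[
\abs{\{c\in G:\tau^c\in S\setminus S'\}}\le2e\,\rho(S\setminus S').
\]
\end{Lemma}

\begin{proof}
Let $I_{\mathfrak P}=\langle\sigma\rangle$ have order $o$. If
$\tau^c\in S\setminus S'$, then $\langle\tau^c\rangle\le S$ has order at
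least $o/e$, and at least half of its elements lie outside $S'$. So the
place $c^{-1}\mathfrak P$ contributes at least $o/(2e)$ to
$\rho(S\setminus S')$. Each place arises from at most $o$ elements $c$.
\end{proof}

We also need Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti}. If a
function field $E$ over $\bK$ is the compositum of subfields $E_1$ and
$E_2$ of indices $n_1$ and $n_2$, then
\begin{equation}\label{CS}
g(E)\le n_1g(E_1)+n_2g(E_2)+(n_1-1)(n_2-1).
\end{equation}

\subsection{Translation of the arithmetic problem}

Frey \cite{Fre} deduced the following from Faltings' theorem on
subvarieties of abelian varieties. If a curve over a number field $K$ has a
$K$-rational point, and infinitely many points of degree at most $d$ over
$K$, then it has a non-constant function over $K$ of degree at most $2d$.

\begin{Proposition}\label{translate}
Let $f:X\to Y$ be a cover over a number field $K$.
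\begin{itemize}
\item[(a)] If $m_d(f)\ge1$, then there are a field $K'\supseteq K$ with
$[K':\QQ]\le d$ and a non-constant $t\in Y(\Lambda)$ such that
$m_d(f)\le\nu_{K'}(f,t,2d^2)$.
\item[(b)] Let $K=\QQ$. For all but finitely many $a\in Y(\QQ)$ there is a
regular $t\in Y(\Lambda)$ with $\deg_u t\le2$ such that, for every $d$,
the fiber $f^{-1}(a)$ has at most $\nu_\QQ(f,t,2d)$ points of degree at
most $d$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $M$ be a Galois closure of $K(X)|K(Y)$. For $a\in Y(\bK)$ not a branch
point, choose a place of $M$ above the closed point given by $a$, and let
$M_a$ be its decomposition field. Then $M_a$ has a place above that point
with residue field $K(a)$. Let $t\in Y(M_a)$ be the point given by the
inclusion $K(Y)\subseteq M_a$. The degrees over $K(a)$ of the points of
$f^{-1}(a)$ are the orbit lengths of the decomposition group. So they
agree, counting multiplicities, with the degrees over $M_a$ of the points
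of $f^{-1}(t)$. There are only finitely many possibilities for the field
$M_a$.

To (a). Infinitely many fibers have at least $m_d(f)$ points of degree at
most $d$, and infinitely many of the points $a$ below them give the same
field $M_a=M'$. These $a$ have degree at most $d$. Let $K'$ be the residue
field of one of the resulting places of $M'$, and let $M''$ be the
constant field extension of $M'$ to $K'$. Then $M''$ has a place of degree
$1$, and infinitely many of degree at most $d$, over $K'$. Frey's theorem
gives $u\in M''$ with $[M'':K'(u)]\le2d$. A point of degree at most $d$
over $M'$ has degree at most $2d^2$ over $K'(u)$.

To (b). Discard the branch points, and the finitely many $a\in Y(\QQ)$
whose field $M_a$ belongs to only finitely many points of $Y(\QQ)$. For
the other $a$, the field $M_a$ has infinitely many places with residue
field $\QQ$. So $\QQ$ is algebraically closed in $M_a$, and there is
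$u\in M_a$ with $[M_a:\QQ(u)]\le2$. The claim follows.
\end{proof}

\section{Group theoretic results}\label{groups}

\subsection{Almost invariant subsets}

The first lemma is a variant of the averaging argument for isoperimetric
inequalities in Cayley graphs, see \cite{BS}.

\begin{Lemma}\label{iso}
Let $Q$ be a generating set of a finite group $G$, let $R\subseteq G$, and
let $\beta>0$. Suppose that $\abs{Rq\setminus R}\le\beta$ for all $q\in Q$,
and that $\abs{Q}>27\beta$. Then $\abs{R}<3\beta$ or
$\abs{G\setminus R}<3\beta$.
\end{Lemma}

\begin{proof}
The number $\abs{Rq\setminus R}=\abs{R\setminus Rq}$ is unchanged if we
invert $q$ or replace $R$ by its complement. So assume that
$1\in Q=Q^{-1}$ and $\abs R\le\abs G/2$. Suppose that $\abs R\ge3\beta$,
and set $r=\lfloor\abs R/(3\beta)\rfloor\ge\abs R/(6\beta)$.

For $a\in Q^r$ we have $\abs{Ra\setminus R}\le r\beta\le\abs R/3$. As
$\sum_{a\in G}\abs{Ra\cap R}=\abs R^2$, this gives
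$\abs{Q^r}\le3\abs R/2<\abs G$. Hence for $0\le3i\le r-1$ there is an
element $a_i$ of word length exactly $3i$ with respect to $Q$. The sets
$a_iQ$ are pairwise disjoint subsets of $Q^r$, and there are at least
$r/3$ of them. Therefore
\[
\frac{\abs R\abs Q}{18\beta}\le\abs{Q^r}\le\frac{3\abs R}{2},
\]
contrary to $\abs Q>27\beta$.
\end{proof}

\subsection{Conjugacy classes which almost lie in a subgroup}

We use the theorem of Mader \cite{Mad} (see also \cite[Lemma 3.3.3]{GR})
that in a finite connected vertex transitive graph of valency $v$, at
least $v$ edges leave each non-empty proper set of vertices.

\begin{Lemma}\label{blocks}
Let $A$ be a permutation group on a set $\Omega$ of size $n$, let $G$ be a
transitive normal subgroup, and let $H\le G$. Suppose that $A=DG$, where
$D$ normalizes $H$. Let $1\ne\tau\in G$, and suppose that $\tau^c\notin H$
for at most $\kappa\abs G/n$ elements $c\in G$. Then $\Omega$ has an
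$A$-invariant partition into blocks of size at least $2$, such that all but
at most $\kappa$ orbits of $H$ are unions of blocks.
\end{Lemma}

\begin{proof}
Choose $y\in\Omega$ with $\tau y\ne y$. Let $\Gamma$ be the graph on
$\Omega$ with edges $\{ay,a\tau y\}$, $a\in A$, and let $v\ge1$ be its
valency. Take the components of $\Gamma$ as the blocks.

As $D$ normalizes $H$, the proportion of elements $a$ with
$a\tau a^{-1}\notin H$ is the same in each coset $\delta G$, $\delta\in D$.
So it is at most $\kappa/n$ in $A$. If $a\tau a^{-1}\in H$, then $ay$ and
$a\tau y$ lie in one $H$-orbit. Each of the $nv/2$ edges arises from the
same number of elements $a$. Thus at most $\kappa v/2$ edges join different
$H$-orbits.

An $H$-orbit which is not a union of blocks meets some component in a
non-empty proper subset, so at least $v$ edges leave it. An edge leaves at
most two orbits, and the assertion follows.
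\end{proof}

\section{The genus condition}\label{genus}

\subsection{Fixed points of inertia elements}

Keep the hypotheses of Theorem \ref{structure} and the notation of Section
\ref{four}. Set $\lambda=6d+2g$, and let $w=\abs G/n$ be the order of a
point stabilizer. We show that the stabilizers of the points of $B$ contain
nearly the same inertia elements, and deduce that $f$ is ramified almost
like a Galois cover. For symmetric monodromy groups, Castelnuovo's
inequality is used to a similar end in \cite{NZ}, where the passage to
almost Galois ramification is credited to Do and Zieve.

\begin{Lemma}\label{close}
If $x,y\in B$, then $\rho(G_x\setminus H)\le2dw$ and
$\rho(G_x\setminus G_y)\le\lambda w$.
\end{Lemma}

\begin{proof}
For a finite extension $E$ of $\bK(x)$ set
\[
\epsilon(E)=\frac{2g(E)-2}{[E:\bK(x)]}-(2g-2).
\]
By the Riemann--Hurwitz formula, $\epsilon(E)$ does not decrease when $E$
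is enlarged. The fixed field $E_x$ of $G_x\cap H$ lies in $\bK(u,x)$, and
\eqref{RH} gives $\rho(G_x\setminus H)=w\,\epsilon(E_x)$. Let
$m=[\bK(u,x):\bK(x)]$. By \eqref{CS}, the genus of $\bK(u,x)$ is at most
$mg+(m-1)(d-1)$. So $\epsilon(\bK(u,x))\le2d(m-1)/m$, which proves the
first claim.

From \eqref{orbit} we get $\abs H\le d\abs{H\cap G_y}\le dw$. Thus
\eqref{RH} yields
\[
\rho(H)-\rho(G_y)=w(2g-2)-\abs H(2g_H-2)\le(2g+2d)w.
\]
Hence
$\rho(H\setminus G_y)=\rho(H)-\rho(G_y)+\rho(G_y\setminus H)\le(2g+4d)w$.
Now use $G_x\setminus G_y\subseteq(G_x\setminus H)\cup(H\setminus G_y)$.
\end{proof}

\begin{Proposition}\label{alternative}
Suppose that $\abs B>10^4\lambda$, and that no block of $G$ other than
$\Omega$ contains $B$. Then one of the following holds.
\begin{itemize}
\item[(a)] $f$ is Euclidean.
\item[(b)] There is $1\ne\tau\in G$ such that $\tau^c\notin H$ for at most
$40\lambda w$ elements $c\in G$.
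\end{itemize}
\end{Proposition}

\begin{proof}
Fix $x\in B$, and set $Q=\{q\in G:qx\in B\}$, so $\abs Q=\abs Bw$. Since
$G_x\subseteq Q$, the set $\langle Q\rangle x$ is a block containing $B$.
Hence $Q$ generates $G$.

Let $\sigma$ generate an inertia group, let $1\le e\le6$, and set
$\tau=\sigma^e$ and $R=\{c\in G:\tau^c\in G_x\}$. Then $\tau$ has
$\abs R/w$ fixed points on $\Omega$. For $q\in Q$ we have
$Rq^{-1}=\{c:\tau^c\in G_{qx}\}$. So Lemmas \ref{weight} and \ref{close}
give
\[
\abs{Rq\setminus R}=\abs{R\setminus Rq^{-1}}\le2e\lambda w.
\]
Lemma \ref{iso} applies with $\beta=2e\lambda w$. We conclude that $\tau$
fixes fewer than $6e\lambda$ points, or moves fewer than $6e\lambda$
points.

Suppose that the second case occurs for some such $\tau\ne1$. Then
$\tau^c\notin G_x$ for fewer than $36\lambda w$ elements $c$. By Lemmas
\ref{weight} and \ref{close}, $\tau^c\in G_x\setminus H$ for at most
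$24dw\le4\lambda w$ elements $c$. So (b) holds.

We may therefore assume that each $\sigma^e\ne1$ with $e\le6$ fixes fewer
than $6e\lambda$ points. Let $\sigma_1,\dots,\sigma_s$ be inertia
generators, one for each branch point of $f$. Let $o_i$ be the order of
$\sigma_i$, and set $o_i'=\min(o_i,7)$. For each $e<o_i'$, the element
$\sigma_i$ has fewer than $6\lambda$ cycles of length $e$. So it has at
most $n/o_i'+36\lambda$ cycles in all. With $g_Y$ the genus of $Y$, set
\[
\chi=2g_Y-2+\sum_i\Bigl(1-\frac1{o_i}\Bigr),\qquad
\chi'=2g_Y-2+\sum_i\Bigl(1-\frac1{o_i'}\Bigr).
\]
The Riemann--Hurwitz formula for $f$ gives $2g-2\ge n\chi'-36\lambda s$,
hence
\begin{equation}\label{chi}
n\chi'\le(36s+1)\lambda.
\end{equation}

Suppose that $f$ is not Euclidean, so $\chi>0$. Then also $\chi'>0$. For
otherwise some $o_i'$ equals $7$, so $g_Y=0$, and either $s\le2$ or the
$o_i'$ are $2,2,7$; in these cases $\chi<0$. As in the proof of Hurwitz's
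bound, $\chi'>0$ implies $\chi'\ge1/42$. Therefore
$s\le2\chi'+4\le170\chi'$, and \eqref{chi} gives
$n\le(36\cdot170+42)\lambda<10^4\lambda$. This contradicts $n\ge\abs B$.
\end{proof}

\subsection{Proof of Theorem \ref{structure}}

We use induction on $n=\deg f$. If $\abs B\le c_0d(d+g)$, take $\pi=f$,
$h=\mathrm{id}$, $t_0=t$ and $B_0=\emptyset$. This covers the case $n=1$.
So assume that $\abs B>c_0d(d+g)\ge10^4\lambda d$.

Let $\Delta$ be the smallest block of $G$ containing $B$. The group $D$
normalizes $H$, so it preserves $B$ by \eqref{orbit}. It also normalizes
$G$, so it preserves $\Delta$. As $A=DG$, the $G$-translates of $\Delta$
form an $A$-invariant partition. We obtain a factorization $X\to Y_1\to Y$
over $K$, where $\Delta$ is the fiber over a point $t_1$ with
$K(u,t_1)=K(u,t)$. If $\Delta\ne\Omega$, then we are done by induction,
applied to $X\to Y_1$ and $t_1$.

Thus assume that $\Delta=\Omega$, and apply Proposition
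\ref{alternative}. In case (a) take $\pi=\mathrm{id}$, $h=f$, $t_0=t$ and
$B_0=B$.

In case (b) apply Lemma \ref{blocks}, with $\kappa=40\lambda$, to the
permutation group which $A$ induces on $\Omega$. We get $f=f'\circ\pi_1$
over $K$, where $\pi_1:X\to X'$ has degree $b\ge2$. Call $x\in B$
\emph{good} if $Hx$ is a union of fibers of $\pi_1$. At most
$40\lambda d\le240d(d+g)$ points of $B$ are not good. So good points exist,
and $b\le d$. By \eqref{orbit}, a good point $x$ satisfies
\[
[\bK(u,x):\bK(u,\pi_1(x))]=b,\qquad \gdeg_u\pi_1(x)\le d/b.
\]

Apply the induction hypothesis to $f'$, $t$ and $d/b$. It gives $\pi'$,
$h$, $t_0$ and $B_0'$. Set $\pi=\pi'\circ\pi_1$, and let $B_0$ consist of
the good points $x$ with $\pi_1(x)\in B_0'$. Then (ii) holds. The genus
$g'$ of $X'$ is $0$ if $g=0$, and is at most $(g+1)/2$ otherwise. Since
$d\ge2$, we get $d/b+g'\le\frac23(d+g)$ in both cases. Hence
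\[
\abs{B\setminus B_0}\le240d(d+g)+b\,c_0\frac db\Bigl(\frac db+g'\Bigr)
\le\Bigl(240+\frac23c_0\Bigr)d(d+g),
\]
and (i) follows.\qed

\medskip
If $x\in B_0$, then (ii) implies $[K(u,x):K(u,\pi(x))]=\deg\pi$ as well. So
in the situation of Theorem \ref{structure} we have
\begin{equation}\label{count}
\nu_K(f,t,d)\le c_0d(d+g)+k\,\nu_K(h,t_0,d/k),\qquad k=\deg\pi.
\end{equation}
The last term is zero if $k>d$.

\subsection{Curves of large genus}

The bound \eqref{count} depends on $g$. We remove this dependence by
passing to a quotient of $X$. The cover $f$ need not factor through the
quotient, so it has to be replaced too. The genus estimate in the first
step below is known, see \cite{Poo}.

\begin{Proposition}\label{large}
Let $f:X\to Y$ be a cover over $K$, let $t\in Y(\Lambda)$ be non-constant,
and set $\gamma=\deg_u t$. Suppose that $\nu_K(f,t,d)>0$. Then there are a
positive integer $b\le d$, a cover $f':X'\to\PP$ over $K$ with $X'$ of
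genus at most $(d/b)^2$, and non-constant elements $t_1,\dots,t_s$ of the
normal closure of $K(u,t)|K(u)$, such that $s\le(b+1)^{\gamma-1}$ and
\[
\nu_K(f,t,d)\le b\sum_{i=1}^s\nu_K(f',t_i,d/b).
\]
\end{Proposition}

\begin{proof}
Let $E\subseteq\bK(X)$ be generated over $\bK$ by all non-constant
functions of degree at most $d$. We will see in the second step that such
functions exist. The field $E$ is stable under $\Gal(\bK|K)$, so it comes
from a cover $\pi:X\to X'$ over $K$. Set $b=\deg\pi\le d$.

\emph{The genus of $X'$.} Choose functions $\phi_1,\dots,\phi_l$ of degree
at most $d$ which generate $E$. Set $E_j=\bK(\phi_1,\dots,\phi_j)$ and
$d_j=d/[\bK(X):E_j]\ge1$. We claim that $g(E_j)\le(d_j-1)^2$. This is clear
for $j=1$. Let $m=[E_{j+1}:E_j]$. Then
$[E_{j+1}:\bK(\phi_{j+1})]\le d_{j+1}=md_j$, so \eqref{CS} and induction
give
\[
g(E_{j+1})\le m(d_j-1)^2+(m-1)(md_j-1)\le(md_j-1)^2.
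\]
For $j=l$ we get the stated bound.

\emph{The fibers of $\pi$.} Let $x\in X(\Lambda)$ be non-constant with
$\gdeg_u x\le d$. We claim that each $x'$ with $\pi(x')=\pi(x)$ is
conjugate to $x$ over $\bK(u)$. Let $W$ be the curve with function field
$\bK(u,x)$, with its maps $u:W\to\PP$ and $\xi:W\to X$. The effective
divisors $\mathfrak d_p=\xi_*u^*(p)$, $p\in\PP(\bK)$, have degree
$\gdeg_u x$ and are linearly equivalent. For a given $p$, the supports of
$\mathfrak d_p$ and $\mathfrak d_{p'}$ are disjoint for all but finitely
many $p'$. So $\mathfrak d_p$ is the divisor of zeros of a non-constant
function of degree at most $d$. That function lies in $E$, so
$\mathfrak d_p$ is a pullback under $\pi$. Hence the image of $W$ in
$\PP\times X$ is the full preimage of its image in $\PP\times X'$. The
point $(u,x')$ therefore lies on this irreducible curve, which proves the
claim. In particular, $\deg_u\pi(x)=(\deg_u x)/b$.

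\emph{The new cover.} Choose a non-constant $y\in K(Y)$. The characteristic
polynomial of $y\circ f$ for the extension $K(X)|K(X')$ has a non-constant
coefficient. Call it $f'$. Let $x\in f^{-1}(t)$ with $\deg_u x\le d$. Then
$f'(\pi(x))$ is a fixed symmetric function of the $b$ values $y(f(x'))$
with $\pi(x')=\pi(x)$. By the claim, each $f(x')$ is one of the $\gamma$
conjugates of $t$ over $K(u)$. There are at most $(b+1)^{\gamma-1}$
multisets of $b$ such conjugates. Let $t_1,\dots,t_s$ be the values
$f'(\pi(x))$ which occur. The inequality follows, as $\pi$ is at most
$b$-to-$1$.
\end{proof}

\section{Covers with Euclidean ramification type}\label{euclid}

\subsection{Fibers and torsion points}

\begin{Proposition}\label{torsion}
Let $h$ be a Euclidean cover over $K$, let $t$ be a non-constant point of
its target, and suppose that $\nu_K(h,t,d)>60$. Then there is an algebraic
group $E$ over $K$, either $\mathbb G_m$ or an elliptic curve, such that
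\[
\nu_K(h,t,d)\le6d^2\cdot\abs{\{P\in E(\bK)_{\rm tors}:[K(P):K]\le6d\}}.
\]
\end{Proposition}

\begin{proof}
Use the notation of Section \ref{four} for $h$. We have $\abs G>60$. If $L$
has genus $0$, then $G$ is cyclic or dihedral, and we let $T$ be its
largest cyclic subgroup. If $L$ has genus $1$, let $T$ be the group of
translations in $G$; its non-trivial elements are those elements of $G$
which fix no place of $L$. In both cases $T$ is abelian, generated by two
elements, normal in $A$, and of index at most $6$ in $G$.

Call $x\in\Omega$ \emph{small} if $\deg_u x\le d$. Choose a $T$-orbit
$\Delta$ which contains at least one sixth of the small points. The points
of $\Delta$ have a common stabilizer $T_0$ in $T$, and $V=T/T_0$ acts
regularly on $\Delta$. Write $V$ additively, and let $x-y\in V$ be the
element which maps $y$ to $x$. The group $V$ acts faithfully on the fixed
field $L'$ of $T_0$. The stabilizer $A_\Delta$ of the set $\Delta$
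normalizes $T_0$. So it acts on $L'$, and by conjugation on $V$, where
$\alpha\in A_\Delta$ maps $x-y$ to $\alpha x-\alpha y$.

Let $O$ be the orbit of one small point of $\Delta$ under
$D\cap A_\Delta$, so $\abs O\le d$. For $x\in\Delta$ set
\[
v(x)=\sum_{y\in O}(x-y)\in V.
\]
We have $v(x)-v(x')=\abs O\cdot(x-x')$, and $V$ is generated by two
elements. So the map $v$ is at most $d^2$-to-$1$.

Let $x\in\Delta$ be small and $\alpha\in\Gal(\Lambda|K(u,x))$. Then
$\alpha$ induces an element of $D$ which fixes $x$, hence preserves
$\Delta$ and $O$. Therefore
\begin{equation}\label{commute}
\alpha\text{ commutes with }v(x)\text{ on }L'.
\end{equation}
It remains to embed $V$ into $E(\bK)$ in such a way that these $v(x)$ have
degree at most $6d$ over $K$.

Suppose that $L$ has genus $0$. Then $L'=\bK(z)$, where $V$ multiplies $z$
by roots of unity. This embeds $V$ into $\mathbb G_m(\bK)$. If $v(x)$
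multiplies $z$ by $\zeta$, then by \eqref{commute} it multiplies the
generator $\alpha(z)$ of $L'$ by $\alpha(\zeta)$. The multiplier of a
linear fractional map of finite order is well defined up to inversion, so
$\alpha(\zeta)=\zeta^{\pm1}$. Thus $\zeta$ has degree at most $2$ over
$K(u,x)$, and $[K(\zeta):K]=[K(u,\zeta):K(u)]\le2d$.

Suppose that $L$ has genus $1$. Then so has $L'$. The group
$\Gal(L|K(x))\le A_\Delta$ acts on $L'$ and maps onto $\Gal(\bK|K)$. So the
$j$-invariant of $L'$ lies in $K$. Choose an elliptic curve $E$ over $K$
with this invariant, and identify $L'$ with $\bK(E)$. Then $V$ becomes a
group of translations, and $v(x)$ is the translation by a torsion point
$P$. On $\bK(E)$, the automorphism $\alpha$ is the product of its action on
the coefficients and an automorphism over $\bK$. Hence it conjugates the
translation by $P$ to the translation by $\omega(\alpha(P))$, for some
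automorphism $\omega$ of the elliptic curve $E$ over $\bK$. There are at
most $6$ such automorphisms. So \eqref{commute} shows that $P$ has at most
$6$ conjugates over $K(u,x)$, and $[K(P):K]\le6d$.
\end{proof}

\begin{Corollary}\label{eucbound}
Let $h$ be a Euclidean cover over a number field $K$, and let $t$ be
non-constant. Then $\nu_K(h,t,d)$ is bounded in terms of $d$ and $[K:\QQ]$.
If $K=\QQ$, then $\nu_\QQ(h,t,d)=O(d^{10})$ with an absolute constant.
\end{Corollary}

\begin{proof}
We may assume that $d\ge1$. By Theorem \ref{tors}(a), or by the
irreducibility of the cyclotomic polynomials, the points $P$ in Proposition
\ref{torsion} have order at most some $M$ which depends only on
$d[K:\QQ]$. So there are at most $M^3$ of them. For $K=\QQ$ we may take
$M=O(d^{8/3})$, by Theorem \ref{tors}(b) with $\epsilon=1/6$, or by
$\varphi(j)\ge\sqrt{j/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(a) and (b)}

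To (a). By Proposition \ref{translate}(a) it suffices to bound
$\nu_K(f,t,d)$ in terms of $d$ and $[K:\QQ]$, for all covers $f$ over a
number field $K$ and all non-constant $t$. We may assume that this number
is positive, so $\deg_u t\le d$. Proposition \ref{large} reduces us to the
case that $X$ has genus at most $d^2$, where again we may assume that
$\deg_u t\le d$. Replace $K$ by its algebraic closure in $K(u,t)$. This is
an extension of degree at most $d$, and it makes $t$ regular. Now apply
\eqref{count} and Corollary \ref{eucbound}.

To (b). By Proposition \ref{translate}(b) it suffices to show that
$\nu_\QQ(f,t,d)=O(d^{10})$ if $t$ is regular and $\deg_u t\le2$. Assume
that this number is positive, and apply Proposition \ref{large}. We have
$s\le b+1$. The extension $\QQ(u,t)|\QQ(u)$ is normal, so the $t_i$ lie in
$\QQ(u,t)$ and are regular. With $m=d/b\ge1$, inequality \eqref{count} and
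Corollary \ref{eucbound} give
\[
\nu_\QQ(f',t_i,m)\le c_0m(m+m^2)+k\cdot O\bigl((m/k)^{10}\bigr)=O(m^{10}).
\]
Hence $\nu_\QQ(f,t,d)\le b(b+1)\cdot O((d/b)^{10})=O(d^{10})$.\qed

\begin{proof}[Proof of Corollary \ref{hilbert}]
Let $X$ be the smooth projective model of $F=0$, and let $f$ be the
function $T$. For all but finitely many $a\in\QQ$, the roots of $F(a,Z)$
are simple and form a Galois set isomorphic to $f^{-1}(a)$. Suppose also
that $a$ is not an exception in Theorem \ref{main}(b). If $d$ is the
largest degree of an irreducible factor, then $n\le cd^{10}$, which is the
first claim. For any $d\ge1$, at most $2cd^9$ irreducible factors have
degree in $(d/2,d]$. So $O(d^9)$ factors have degree at most $d$, while at
most $n/d$ have larger degree. Take $d=n^{1/10}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sym}]
Set $d=r[K:\QQ]$. Remove from $\operatorname{Sym}^rY$ the divisors which
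contain one of the finitely many points whose fiber has more than $N(d)$
points of degree at most $d$. A $K$-rational divisor above a remaining
divisor $a_1+\dots+a_r$ has the form $x_1+\dots+x_r$, where
$x_i\in f^{-1}(a_i)$ has degree at most $d$.
\end{proof}

\section{Dickson polynomials and the sharp exponent}\label{dickson}

For polynomials, the elliptic curves disappear, and we can count more
carefully. Recall that the Dickson polynomial $D_n(\delta,Z)$ is determined
by $D_n(\delta,z+\delta/z)=z^n+(\delta/z)^n$. We use that there are $O(M)$
positive integers $j$ with $\varphi(j)\le M$ \cite{Bat}. Hence there are
$O(M^2)$ roots of unity of degree at most $M$ over $\QQ$. The first step of
the next proof is the usual argument for Schinzel's theorem on abelian
binomials \cite{Sch}.

\begin{Lemma}\label{radical}
Let $F$ be a field of characteristic $0$ in which the algebraic closure of
$\QQ$ has degree at most $2$. Let $\theta\in F^\times$ and $n\ge1$. Then
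$Z^n-\theta$ has $O(d^2)$ roots of degree at most $d$ over $F$, with an
absolute constant.
\end{Lemma}

\begin{proof}
Let $\mu$ be the group of all roots of unity, and fix a root $z_0$. The
degree $r=[F(\mu,z_0):F(\mu)]$ does not depend on the root, and
$y=z_0^r\in F(\mu)$ by Kummer theory. We first show that
$y^{12}\in F^\times\mu$.

For $\alpha$ in the abelian group $\Gal(F(\mu)|F)$, the quotient
$\eta_\alpha=\alpha(y)/y$ is an $n$th root of unity. Let $\alpha$ act on
the $n$th roots of unity as the $a_\alpha$th power. From
$\alpha\beta(y)=\beta\alpha(y)$ we get
$\eta_\beta^{a_\alpha-1}=\beta(\eta_\alpha)/\eta_\alpha$. So
$y^{a_\alpha-1}/\eta_\alpha$ is fixed by every $\beta$, and lies in $F$.
Therefore the order $j$ of $y$ modulo $F^\times\mu$ divides $n$ and each
$a_\alpha-1$. It follows that $F$ contains the $j$th roots of unity, so $j$
divides $12$.

Thus there is $\theta_0\in F^\times$ such that each root $z$ satisfies
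$z^{12r}=\zeta_z\theta_0$ with $\zeta_z\in\mu$. As $\zeta_z\in F(z)$, we
have
\[
[F(z):F]\ge r\,[F(\zeta_z):F]\ge\tfrac12r\,[\QQ(\zeta_z):\QQ].
\]
If $z$ has degree at most $d$, then there are $O(d^2/r^2)$ possibilities
for $\zeta_z$, and each belongs to at most $12r$ roots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
By Proposition \ref{translate}(b) and \eqref{count} with $g=0$, it suffices
to show that $\nu_\QQ(h,t_0,d)=O(d^2)$ for the cover $h$ and the point
$t_0$ of Theorem \ref{structure}. Set $F_0=\QQ(u,t_0)=\QQ(u,t)$, a field in
which $\QQ$ is algebraically closed.

Since $f$ is totally ramified above $\infty$, each of $X_0$ and $Y_0$ has a
unique, hence rational, point above $\infty$. So we may take $h\in\QQ[Z]$.
We may assume that $n=\deg h>60$. The inertia group at $\infty$ has order
$n$, so the Galois closure has genus $0$, and the ramification type is
$(n,n)$ or $(2,2,n)$. In the first case both branch points are rational.
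Hence, up to linear fractional changes over $\QQ$, we have
$h=D_n(\delta,Z)$ with $\delta\in\QQ$, where $\delta=0$ in the first case
\cite[Theorem 5.2]{GMS}.

Choose $\theta\ne0$ with $\theta+\delta^n/\theta=t_0$, and set
$F=F_0(\theta)$, so $[F:F_0]\le2$. Each $x\in h^{-1}(t_0)$ has the form
$z+\delta/z$ with $z^n=\theta$. If $\deg_u x\le d$, then $z$ has degree at
most $2d$ over $F$. The claim follows from Lemma \ref{radical}.
\end{proof}

\subsection*{A remark about the exponent}

We do not know the best exponent in Theorem \ref{main}(b). It is at least
$2$. The points which the proof discards before it reaches a Euclidean
cover number $O(d^2)$ for rational functions and $O(d^3)$ in general. The
rest of the exponent $10$ comes from the count of division points on
elliptic curves over $\QQ$ in Section \ref{euclid}. It would be interesting
to know whether the exponent $2$ holds for all covers.

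\end{document}
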